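\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\sA}{{\mathcal A}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sU}{{\mathcal U}}
\newcommand{\Bir}{{\rm Bir}\,}
\newcommand{\PGL}{{\rm PGL}}

\title[Adelic orbits on Calabi-Yau manifolds]{On strong approximation for
birational automorphism groups of Calabi-Yau manifolds of Wehler type}
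\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $V$ be a general Calabi-Yau manifold of Wehler type over $\Q$, of large
dimension. We prove that, away from finitely many places, the universal
Coxeter group $\Bir(V)$ acts ergodically on a set of adelic points of positive
measure. For a set of $V$ that is Zariski dense in moduli, we find a rational
point whose orbit has adelic closure of positive measure. The flops of $V$ are
what make different primes independent.
\end{abstract}

\maketitle

\section{Introduction}\label{sect1}

We work over $\Q$, its completions and its residue fields. The main results
are Theorems \ref{main1} and \ref{main2}.

Oguiso \cite{Og26} asks when a birational automorphism of a Calabi-Yau manifold
has a Zariski dense orbit. Over uncountable fields he finds such automorphisms
on all Calabi-Yau manifolds of Wehler type, and he points out how little is
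known over countable fields. Over a number field, dense orbits matter because
they supply rational points, and Zariski density is only the coarsest measure
of how many they supply. For linear groups there is a much finer statement: a
finitely generated Zariski dense subgroup of a simply connected, absolutely
simple $\Q$-group has open closure in the adelic points away from finitely many
places \cite{MVW84}. We look for an analogue for birational automorphism groups.

Let $V$ be a Calabi-Yau manifold over $\Q$ and let $v$ be a place with
$V(\Q_v)\ne\emptyset$. The volume form defines a probability measure $\mu_v$ on
$V(\Q_v)$. For a set $T$ of places, we give $V_T:=\prod_{v\in T}V(\Q_v)$ the
product measure. When $T$ consists of all places, this is the adelic space
$V(\A_\Q)$ with its normalized Tamagawa measure. For $\Gamma\subset\Bir(V)$, the
\emph{orbit} $\Gamma x$ is the set of points $g(x)$, where $g\in\Gamma$ is defined
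at $x$. A subset is \emph{stable} if it contains the orbits of its points.

\begin{question}\label{ques}
Is there a point $x\in V(\Q)$ whose orbit under $\Bir(V)$ has closure of
positive measure in $V(\A_\Q)$?
\end{question}

This requires the orbit to fill nearly all of $V(\F_p)$ for \emph{every} large
$p$, with a summable error, and to do so for all these primes simultaneously.

\begin{definition}
Let $d\ge3$ and $N:=d+1$. A Calabi-Yau manifold \emph{of Wehler type} is a
general hypersurface $V=\{F=0\}\subset(\BP^1)^N$ of multidegree $(2,\dots,2)$.
Forgetting the $k$-th coordinate is a map of degree two on $V$, with covering
involution $\iota_k$. We put $\Gamma:=\langle\iota_1,\dots,\iota_N\rangle$.
\end{definition}

By Cantat and Oguiso \cite[Theorem 1.3]{CO15}, $\Gamma=\Bir(V)$, and this is the
universal Coxeter group of rank $N$. Here and below, \emph{general} refers to a
dense Zariski open set of forms $F$.

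\begin{theorem}\label{main1}
There is an integer $d_0$ with the following property. Let $V$ be a general
Calabi-Yau manifold of Wehler type over $\Q$ of dimension $d\ge d_0$. Then there
are a finite set of places $S\ni\infty$, non-empty $\Gamma$-stable open sets
$\Omega_p\subset V(\Q_p)$ for $p\notin S$, and a dense Zariski open set
$V^\circ\subset V$, such that:
\begin{enumerate}
\item $\mu_p(\Omega_p)\ge 1-Cp^{-2}$, where $C$ depends only on $d$. In
particular, $\Omega:=\prod_{p\notin S}\Omega_p$ has positive measure.
\item The action of $\Gamma$ on each $\Omega_p$ is weakly mixing, and its action
on $\Omega$ is ergodic.
\item Let $x\in V^\circ(\Q)$, let $\Sigma:=\{p\notin S\mid x\in\Omega_p\}$, and
let $T$ be a finite set of places disjoint from $\Sigma$. Then the closure $R_T$
of $\Gamma x$ in $V_T$ is a neighbourhood of $x$, and the closure of $\Gamma x$
in $V_T\times V_\Sigma$ is $R_T\times\prod_{p\in\Sigma}\overline{\Omega}_p$.
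\end{enumerate}
\end{theorem}

The second theorem answers Question \ref{ques} on a Zariski dense subset of the
moduli space.

\begin{theorem}\label{main2}
Let $d\ge d_0$. For a Zariski dense set of forms $F$ with rational
coefficients, there are a point $x\in V(\Q)$, a finite set of places $S$ and a
non-empty open set $U\subset V_S$ such that
$$\overline{\Gamma x}\ \supset\ U\times\prod_{p\notin S}\Omega_p
\quad\text{in } V(\A_\Q).$$
In particular, the closures of $\Gamma x$ and of $V(\Q)$ have positive measure,
and for every large prime $p$ the reduction of $\Gamma x$ misses only
$O(p^{d-2})$ points of $V(\F_p)$.
\end{theorem}

\begin{remark}
(1) The model for these statements is the affine Markoff surface. Bourgain,
Gamburd and Sarnak \cite{BGS16} found a giant orbit of the Vieta involutions
modulo $p$, and Chen \cite{Ch24} completed the proof of transitivity for all
large $p$. Meiri and Puder \cite{MP18} treated suitable composite moduli by
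means of permutation groups. For Wehler K3 surfaces, orbits over finite fields
are studied in \cite{FLST}, and real and complex orbits in \cite{CD}.

(2) Corvaja and Zannier \cite{CZ17} ask whether a simply connected variety with
Zariski dense rational points satisfies weak approximation away from finitely
many places. Theorem \ref{main2} gives this up to sets of measure $O(p^{-2})$.
Earlier results in this direction concern $p$-adic density on special K3
surfaces \cite{SD13}, \cite{Pa13}, \cite{KNS26}, or the Hilbert property
\cite{CZ17}, \cite{De20}. The latter follows from Theorem \ref{main2} for the
manifolds there, by \cite[Theorem 3.6.2]{Se92}.

(3) We do not prove that $\overline{\Omega}_p=V(\Q_p)$. Our results concern the
group $\Bir(V)$, and they do not settle the Zariski dense orbit conjecture for a
single map over $\overline{\Q}$. The value of $d_0$ given in Section
\ref{sect2} is enormous, and we have not tried to reduce it.
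\end{remark}

Moving a point alternately along several elliptic fibrations is a well-known
method; see \cite{SD13} and \cite{CD}, and \cite{BGS16} for conics. We add two
ingredients. First, when $d$ is large, the low-dimensional slices of one fixed
$V$ behave modulo $p$ like random hypersurfaces. This gives a giant orbit with a
summable error (Sections \ref{sect3} and \ref{sect4}). Second, a flop spreads an
arbitrarily small $p$-adic ball along a whole line. This forces weak mixing, and
it also produces rational points that lie in $\Omega_p$ for all large $p$ at
once (Section \ref{sect5}). An automorphism group with good reduction cannot
behave in this way, since it permutes the residue discs.

Theorem \ref{main1} is proved in Section \ref{sect6} and Theorem \ref{main2} in
Section \ref{sect7}.

\section{Preliminaries}\label{sect2}

\subsection{Translations along elliptic fibers}

For a finite set $I$, let $\sF_I$ be the space of forms of multidegree
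$(2,\dots,2)$ on $(\BP^1)^I$, and put $\sF_n:=\sF_{\{1,\dots,n\}}$. We write forms
as polynomials of degree at most two in each affine coordinate $x_i$, and we put
$\partial_i:=\partial/\partial x_i$.

Let $x$ be a zero of $F$. The involution $\iota_k$ is defined at $x$ if $F$ does
not vanish identically on the line through $x$ in direction $k$. Let $E_{ij}(x)$
be the zero scheme of $F$ on the plane $\BP^1\times\BP^1$ through $x$ in
directions $i,j$. If it is a smooth curve, it has genus one and carries two line
bundles $L_i,L_j$ of degree two. Then
$$\tau_{ij}:=\iota_i\iota_j$$
is defined along this curve and acts on it as the translation by
$\pm(L_i-L_j)$. When $V$ is smooth, the elements of $\Gamma$ preserve the volume
form up to sign. So they preserve each $\mu_v$ and are local isomorphisms
wherever they are defined.

If $x$ has finite coordinates and $\partial_jF(x)\ne0$, then the $x_i$ with
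$i\ne j$ are local coordinates at $x$. A \emph{box} is a product of discs (or
intervals) in these coordinates, centered at $x$. An \emph{$i$-segment} of a box
is obtained by fixing all these coordinates except $x_i$.

\begin{lemma}\label{flow}
Let $F$ and $x$ be defined over $\Q_p$, with $\partial_jF(x)\neq0$. Suppose that
$E_{ij}(x)$ is smooth and that $\tau_{ij}$ has infinite order on it. For every
sufficiently divisible $n$, every small enough box has the following property.
For $y$ in the box, the closure $H_y$ of $\langle\tau_{ij}^n\rangle$ in the group
of translations of $E_{ij}(y)(\Q_p)$ is isomorphic to $\Z_p$, and $y+H_y$
contains the $i$-segment through $y$.

In particular, a measurable function invariant under $\tau_{ij}^n$ is almost
everywhere independent of $x_i$ on the box.
\end{lemma}

\begin{proof}
The curves $E_{ij}(y)$ with $y$ near $x$ form a smooth family. The logarithm
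identifies a neighbourhood of the zero section of its Jacobian with the constant
family of groups $\Z_p$. For $n$ sufficiently divisible, $\tau_{ij}^n$ lies in
this neighbourhood at $x$ and has non-zero logarithm. The valuation $e$ of this
logarithm is constant near $x$, so $H_y=p^e\Z_p$. In a small box, the difference
of two points of a segment lies in $p^e\Z_p$. The last assertion follows from
Fubini's theorem, since on each curve an invariant function is invariant under
$H_y$.
\end{proof}

\begin{lemma}\label{open}
Let $F$ and $x$ be defined over $\Q$, with $\partial_jF(x)\ne0$. Suppose that for
every $i\ne j$ the curve $E_{ij}(x)$ is smooth and $\tau_{ij}$ has infinite order
on it. Then for every finite set of places $T$, the closure of the orbit of $x$
in $V_T$ is a neighbourhood of $x$.
\end{lemma}

\begin{proof}
We may assume that $T$ contains $\infty$ and a prime. Choose an even $n$, and a
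box at each prime of $T$, such that Lemma \ref{flow} holds for all $i\neq j$.
Choose also a small real box. Let $B$ be the product of these boxes, and let
$y\in B$ be a rational point. Then $\tau_{ij}$ is a point of infinite order of
the Jacobian $J$ of $E_{ij}(y)$. The closure of $\langle\tau_{ij}^n\rangle$ is the
circle $J(\R)^0$ at $\infty$, and is isomorphic to $\Z_p$ at $p$. Hence its
closure in $\prod_{v\in T}J(\Q_v)$ is the product of these groups. So the orbit
of $y$ is dense in the product of the $i$-segments through $y$. Adjusting one
coordinate after another, we see that the orbit of $x$ is dense in $B$.
\end{proof}

\subsection{Weak mixing}

An action of $\Gamma$ preserving a finite measure on $\Omega$ is \emph{weakly
mixing} if every finite-dimensional invariant subspace of $L^2(\Omega)$ consists
of constants. We recall a standard fact.

\begin{lemma}\label{wm}
Let $\Omega$ be weakly mixing, and let $Y$ be any space with a finite
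$\Gamma$-invariant measure. Then every invariant function in
$L^2(Y\times\Omega)$ depends only on the first variable.
\end{lemma}

\begin{proof}
The function is the kernel of a compact operator $K:L^2(\Omega)\to L^2(Y)$
commuting with $\Gamma$. The eigenspaces of $K^*K$ for non-zero eigenvalues are
finite-dimensional and invariant. Hence $K$ kills the functions of mean zero.
\end{proof}

\subsection{Hypersurfaces containing a product of lines}

We fix
$$m:=4003,\qquad r:=m+3^m,\qquad d\ge d_0:=r+3^r.$$
Let $P:=\{x_{r+1}=\dots=x_N=0\}\simeq(\BP^1)^r$, and let $\Lambda\subset\sF_N$ be
the space of forms vanishing on $P$, regarded as an affine space over $\Z$. For
$F\in\Lambda$ we write
$$F=\sum_{\alpha\ne0}F_\alpha(x_1,\dots,x_r)\,
x_{r+1}^{\alpha_{r+1}}\cdots x_N^{\alpha_N}.$$
For $j>r$, the restriction $\partial_jF|_P$ is one of the $F_\alpha$.

A general member of $\sF_N$ has $3^r$ coefficients as a form in
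$x_1,\dots,x_r$. Since $N-r>3^r$, Bertini's theorem shows that they cut out a
non-empty, smooth, geometrically irreducible variety $B_F\subset\A^{N-r}$.
Therefore the map
\begin{equation}\label{dom}
\Lambda_\Q\times\A^{N-r}\longrightarrow(\sF_N)_\Q
\end{equation}
given by translating the last $N-r$ coordinates is dominant.

\begin{lemma}\label{gen}
There is a non-empty open subscheme $\sU\subset\Lambda$ whose geometric points
$F$ satisfy the following conditions.
\begin{itemize}
\item[(G1)] $V$ is smooth.
\item[(G2)] If $|I|=m$, the common zero locus of the $3^m$ coefficients of $F$,
as a form in $(x_i)_{i\in I}$, has codimension $3^m$.
\item[(G3)] Let $k\ge r+2$ and $I=\{1,\dots,m-1,k\}$. After setting $x_j=0$ for
all $j>k$, these coefficients define a dominant rational map to $\BP(\sF_I)$.
\item[(G4)] Any $s\le26$ of the $F_\alpha$ cut out a smooth irreducible subscheme
of $P$ of codimension $s$.
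\item[(G5)] For $k\le r$, the determinant $\Delta_k$ of $\partial_{r+1}F|_P$,
$\partial_{r+2}F|_P$, $\partial_{r+3}F|_P$, regarded as three quadratic
polynomials in $x_k$, is not identically zero.
\end{itemize}
\end{lemma}

\begin{proof}
The conditions are constructible, so it suffices to check them for general
$F\in\Lambda(\C)$. Condition (G1) follows from \eqref{dom}. In (G2), the
coefficients vary independently in linear systems whose base loci have
codimension at least $N-r-m\ge3^m$. In (G3), setting also $x_{r+1}=\infty$ makes
the coefficients general forms in at least $3^m$ variables. Conditions (G4) and
(G5) hold because the $F_\alpha$ are general.
\end{proof}

The forms in (G4) are part of a system of local coordinates at any of their
common zeros. So the rational map $P\dashrightarrow\BP^{s-1}$ which they define
is generically smooth.

\section{The graph of a random form}\label{sect3}

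In this section $p$ is a large prime, and forms and points are defined over
$\F_p$. The \emph{graph} of a form has its zeros as vertices. It has an edge from
$x$ to $\iota_k(x)$ whenever the form does not vanish identically on the line
through $x$ in direction $k$. Two zeros are \emph{connected} if they lie in the
same component. Random choices are uniform. Our goal is Proposition \ref{key}.

\begin{lemma}\label{order}
Fix $0<\delta\le1/2$. Call $f\in\sF_2$ \emph{$\delta$-good} if it defines a smooth
curve on which the order of $\tau_{12}$ is at least $p^{1-\delta}$ and is prime
to $p$. A random $f$ is $\delta$-good with probability $1-O(p^{-\delta/2})$. The
same holds for a random $f$ vanishing at a given point.
\end{lemma}

\begin{proof}
Singular curves occur with probability $O(1/p)$. A smooth curve is isomorphic to
its Jacobian $J$. An embedding of $J$ is given by $L_1$, by
$t=L_1-L_2\in J(\F_p)$, and by coordinates on the two factors. Translations of
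$J$ change neither $t$ nor the image. So a pair $(J,t)$ accounts for at most
$|\PGL_2(\F_p)|^2\le p^6$ curves, hence for at most $p^7$ of the $p^9$ forms. It
suffices to show that there are $O(p^{2-\delta/2})$ bad pairs $(J,t)$.

There are $O(p)$ elliptic curves over $\F_p$. By \cite[Proposition 1.9]{Le87},
at most $p^{1/2+o(1)}$ of them have any given number of points. This disposes of
the orders divisible by $p$, for which $|J(\F_p)|=p$. Now write
$J(\F_p)\simeq\Z/a\times\Z/b$ with $a\mid b$, and recall that $a\mid p-1$. If
$a\le p^{\delta/3}$, the number of $t$ of order less than $p^{1-\delta}$ is at
most
$$\sum_{n\mid b,\ n<p^{1-\delta}}an\ \le\ p^{1-2\delta/3+o(1)}.$$
If $a>p^{\delta/3}$, the conditions $a\mid p-1$ and $a^2\mid ab$ leave at most
$p^{1/2-2\delta/3+o(1)}$ values of $ab$ in the Hasse interval. So there are at
most $p^{1-2\delta/3+o(1)}$ such $J$. This proves the first assertion.

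The set of bad forms is invariant under $\PGL_2(\F_p)^2$, and a non-zero form has
$O(p)$ zeros. Hence a proportion $O(1/p)$ of the non-zero bad forms vanish at a
given point. This proves the second assertion.
\end{proof}

\begin{lemma}\label{large}
Let $y=(\infty,\dots,\infty)$, and let $G\in\sF_5$ be random subject to $G(y)=0$.
Let $\sA\subset\F_p^5$ be the set of points with finite coordinates that are
connected to $y$. With probability $1-O(p^{-1/400})$, we have $|\sA|\gg p^{3.8}$
and $G$ vanishes identically on no coordinate plane $\BP^1\times\BP^1$.
\end{lemma}

\begin{proof}
There are $O(p^3)$ planes, and $G$ vanishes on each with probability at most
$p^{-8}$. This gives the second assertion.

For $1\le k\le4$ put $\delta_k:=3^{k-1}/200$, so that
$\sum_{j<k}\delta_j=\delta_k/2-1/400$. Let $S_k\subset\F_p^k$ be the set of $c$
such that $y$ is connected to a point with $(x_1,\dots,x_k)=c$ and with
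$x_j=\infty$ for $k<j\le4$. The set $S_0$ has one element. We show by induction
that, with the stated probability,
\begin{equation}\label{Sk}
|S_k|\ge6^{-k}p^{\,k-\delta_1-\dots-\delta_k}.
\end{equation}

For $c\in\F_p^{k-1}$, let $\Pi_c$ be the plane in directions $k,5$ on which
$(x_1,\dots,x_{k-1})=c$ and $x_j=\infty$ for $k<j\le4$. The form $G|_{\Pi_c}$ is
uniformly distributed, subject to vanishing at $y$ if $k=1$. By Lemma
\ref{order}, the expected number of $c$ for which it is not $\delta_k$-good is
$O(p^{k-1-\delta_k/2})$. By Markov's inequality, with probability
$1-O(p^{-1/400})$ this number is less than half of the bound \eqref{Sk} for
$S_{k-1}$. Each good $c\in S_{k-1}$ gives an orbit of $\tau_{k5}$ of length at
least $p^{1-\delta_k}$, and hence at least $p^{1-\delta_k}/3$ elements of $S_k$.
This proves \eqref{Sk}.

Thus $|S_4|\gg p^{3.8}$. Only $O(p^3)$ zeros of $G$ have $x_5=\infty$, and the
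lemma follows.
\end{proof}

\begin{lemma}\label{meet}
Let $\sA,\sA'$ come from two independent forms as in Lemma \ref{large}. Then
$|\sA\cap\sA'|\gg p^{2.6}$ with probability $1-O(p^{-1/400})$.
\end{lemma}

\begin{proof}
The distribution of $\sA'$ is invariant under affine changes of the five
coordinates separately. So we may fix two forms satisfying the conclusion of
Lemma \ref{large} and study $X:=|\sA\cap h\sA'|$ for a random such change $h$. We
have $\E X=|\sA||\sA'|p^{-5}\gg p^{2.6}$.

For $Q\subset\{1,\dots,5\}$, let $n_Q$ be the number of ordered pairs in $\sA$
that agree exactly in the coordinates in $Q$. Define $n'_Q$ in the same way. The
affine group of the line is $2$-transitive, so
$$\frac{\E X^2}{(\E X)^2}
=\sum_Q\frac{n_Qn'_Q}{|\sA|^2|\sA'|^2}\cdot\frac{p^5}{(p-1)^{5-|Q|}}.$$
The term $Q=\emptyset$ is at most $1+O(1/p)$. Since the forms vanish on no plane,
the ratios $n_Q/|\sA|$ and $n'_Q/|\sA'|$ are $O(p^3)$, $O(p^2)$, $O(p)$, $O(p)$,
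$O(1)$ for $|Q|=1,2,3,4,5$ respectively. So the other terms are $O(p^{7-7.6})$.
Chebyshev's inequality completes the proof.
\end{proof}

\begin{proposition}\label{key}
Let $I=D\sqcup J$ with $|D|=3$ and $|J|=4000$. Fix distinct points
$a,a'\in(\BP^1)^D$ and a point $y\in(\BP^1)^J$. Let $H\in\sF_I$ be random subject
to $H(a,y)=H(a',y)=0$. Then $(a,y)$ and $(a',y)$ are connected with probability
$1-O(p^{-2})$.
\end{proposition}

\begin{proof}
We may assume that all coordinates of $y$ are $\infty$. Divide $J$ into $800$
blocks $J_t$ of five elements. Let $H_t\in\sF_{D\cup J_t}$ be obtained by setting
the coordinates in $J\setminus J_t$ equal to $\infty$. Two of these forms have
only the coefficients of $H(\cdot,y)$ in common, so they are independent once
$H(\cdot,y)$ is fixed. It suffices to show that, for any fixed $H(\cdot,y)$, the
two points are connected in the graph of $H_t$ with probability
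$1-O(p^{-1/400})$.

Choose a $3\times3\times3$ grid in $(\BP^1)^D$ containing $a$ and $a'$. For $e$ in
the grid, the forms $G_e:=H_t(e,\cdot)\in\sF_5$ are independent, and each is
random subject to a prescribed value at $y$. Choose a path
$a=e_0,e_1,\dots,e_l=a'$ in the grid, with $l\le3$, which changes in turn each
coordinate where $a$ and $a'$ differ. Let $e'_i$ be the third grid point on the
line through $e_{i-1}$ and $e_i$. All the points $e_i,e'_i$ are distinct.

Fix $G_a$ and $G_{a'}$ satisfying the conclusion of Lemma \ref{meet}. For
$z\in\sA\cap\sA'$, consider the event
$$G_{e_i}(z)=0\quad(0<i<l),\qquad G_{e'_i}(z)\ne0\quad(1\le i\le l).$$
It has probability $\gg p^{-2}$. These events are pairwise independent, because
the evaluations at three distinct points are linearly independent on $\sF_5$. By
Chebyshev's inequality, one of them occurs with probability $1-O(p^{-0.6})$. In
that case $(a,y)$, $(e_0,z),\dots,(e_l,z)$ and $(a',y)$ are connected.
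\end{proof}

\section{A giant component for a fixed manifold}\label{sect4}

From now on, implied constants and the meaning of ``large $p$'' depend only on
$d$, until a form over $\Q$ is fixed in Section \ref{sect6}.

\begin{lemma}\label{equi}
Let $g=(g_1,\dots,g_s)$ with $g_i\in\sF_n(\F_p)$ and $s\le n\le N$. Let
$\epsilon:\F_p^s\to[0,1]$ be invariant under $\F_p^\times$, with mean $\E\epsilon$.
Let $b\in\BP^1(\F_p)^n$ be random.
\begin{enumerate}
\item If $\{g=0\}$ has codimension $s$, then
$\E\,\epsilon(g(b))\ll\E\epsilon+p^{-s}$.
\item If $g$ defines a dominant rational map to $\BP^{s-1}$, then
$\E\,\epsilon(g(b))\ll\E\epsilon+p^{-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $f\ne0$, let $Z_f$ be the closed set where $g$ is a multiple of $f$. Choose
$i$ with $f_i\ne0$. Then $Z_f\cap\{g_i=0\}=\{g=0\}$, and $g_i$ is a section of an
ample line bundle. So in case (1) we have $\dim Z_f\le n-s+1$. Since the degrees
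are bounded, $Z_f$ has $O(p^{n-s+1})$ points and $\{g=0\}$ has $O(p^{n-s})$
points. Summing over $[f]\in\BP^{s-1}(\F_p)$ gives (1). In case (2) the same
dimension bound holds outside a hypersurface of bounded degree.
\end{proof}

\begin{theorem}\label{giant}
Let $p$ be large and $F\in\sU(\F_p)$. The graph of $F$ has a component $\sG$ such
that
$$|V(\F_p)\setminus\sG|\ll p^{d-2}\qquad\text{and}\qquad
|\sG\cap P(\F_p)|\gg p^r.$$
\end{theorem}

\begin{proof}
For $u=(u_3,\dots,u_N)$, let $E_u$ be the fiber of $V$ over $u$, in directions
$1,2$. The forms in $\sF_2$ that do not define a geometrically integral curve
have codimension two. A geometrically integral fiber has $p+O(\sqrt p)$ points.

\emph{Changing one coordinate.} Let $I=\{1,2,k\}\sqcup J$ with $|J|=4000$. Fix
two values $c\ne c'$ of $x_k$ and a point $y\in(\BP^1)^J$. A form $H\in\sF_I$ has
two fibers $E,E'$, over $(c,y)$ and $(c',y)$. Put $\epsilon(H):=1$ if one of them
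is not a geometrically integral curve. Otherwise let $\epsilon(H)$ be the
proportion of pairs in $E(\F_p)\times E'(\F_p)$ that are not connected in the
graph of $H$. There are $O(p^4)$ pairs of points in the two planes. By
Proposition \ref{key}, each is a non-connected pair of zeros with probability
$O(p^{-4})$. Hence
\begin{equation}\label{eps}
\E\epsilon\ll p^{-2}.
\end{equation}

\emph{The first estimate.} Take independent random $u,u'$, and pass from $u$ to
$u'$ by replacing one coordinate at a time. By (G2) and Lemma \ref{equi}(1), all
the fibers met are geometrically integral curves with probability $1-O(p^{-2})$.
Choose independently one random point on each distinct fiber. At the step where
$u_k$ is replaced by $u'_k\ne u_k$, choose any $I$ as above. The coordinates
outside $I$ are uniformly distributed and are independent of those in $I$. By
(G2), Lemma \ref{equi}(1) and \eqref{eps}, the step fails to give connected
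points with probability $O(p^{-2})$. So the first and last points are connected
with probability $1-O(p^{-2})$.

Apart from the negligible event $u=u'$, these two points are independent samples
from the same distribution. Hence some component $\sG$ has mass $1-O(p^{-2})$ for
this distribution. Each point of a geometrically integral fiber has mass
$\gg p^{-d}$. By Lemma \ref{equi}(1), there are $O(p^{N-4})$ other fibers, and
$O(p^{N-11})$ of them are whole planes. Together they contain $O(p^{d-2})$ points.
This proves the first estimate.

\emph{The second estimate.} Start from a random $u$, and replace
$u_N,u_{N-1},\dots,u_{r+2}$ by $0$, in this order. Choose points on the fibers as
before. We now use the sets $I$ of (G3) and Lemma \ref{equi}(2). They show that
the last point $x$ is defined and lies in $\sG$ with probability $1-O(1/p)$. It
takes each value with probability $O(p^{-r})$. So $\sG$ contains $\gg p^r$ points
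$x$ with $x_{r+2}=\dots=x_N=0$.

The line through such a point in direction $r+1$ meets $P$. By (G4), only
$O(p^{r-2})$ of these lines lie in $V$, and they contain $O(p^{r-1})$ points. For
every other $x$, either $x$ or $\iota_{r+1}(x)$ lies in $\sG\cap P(\F_p)$.
\end{proof}

\section{Flops and $p$-adic dynamics}\label{sect5}

In this section $p$ is large and $F\in\sU(\Z_p)$. Identities between measurable
functions are understood to hold almost everywhere.

\begin{definition}
A point $z$ of $P$ over a field of characteristic zero is \emph{regular} if its
coordinates are finite, if $\Delta_k(z)\ne0$ for all $k\le r$, and if for all
$r<i<j\le N$ the curve $E_{ij}(z)$ is smooth and $\tau_{ij}$ has infinite order
on it.
\end{definition}

\begin{lemma}\label{reg}
Almost every point of $P(\Q_p)$ is regular. For each $j>r$, some regular point of
$P(\Q_p)$ is fixed by $\iota_j$.
\end{lemma}

\begin{proof}
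Let $H_j:=\{\partial_jF=0\}\subset P$. By (G4), the Lang--Weil estimate and
Hensel's lemma, $H_j$ is smooth and geometrically irreducible and has a
$\Q_p$-point. Let $Y$ be $P$ or $H_j$, and let $r<i<i'$. By (G4), the map
$z\mapsto E_{ii'}(z)$ on $Y$ dominates one of two linear systems: the
$(2,2)$-curves through the origin, or those tangent there to a given axis. Every
smooth $(2,2)$-curve can be moved into either system by $\PGL_2^2$, over an
algebraic closure. So the condition that $E_{ii'}(z)$ is singular, or that
$\tau_{ii'}$ has a given finite order on it, holds only within a proper closed
subset of $Y$.

The same is true of the condition $\Delta_k=0$, since $\Delta_k$ does not involve
$x_k$ and $Y$ dominates the product of the other factors of $P$. Hence almost
every point of $Y(\Q_p)$ is regular. Finally, $\iota_j$ is defined at a regular
point of $H_j$ and fixes it.
\end{proof}

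The next proposition is where the flops are used.

\begin{proposition}\label{flop}
Let $M\ge1$. The regular points $z\in P(\Q_p)$ have open neighbourhoods
$W_z\subset V(\Q_p)$ with the following property. Let $\phi:V(\Q_p)\to\C^n$ be
measurable, and suppose that
$$\phi\circ\tau_{ij}^M=\phi\quad(i\ne j),\qquad
\phi\circ\iota_k=\rho_k\phi\quad(1\le k\le N)$$
for some constant matrices $\rho_k$. Then there is a vector $v$, fixed by all the
$\rho_k$, such that $\phi=v$ on every $W_z$.
\end{proposition}

\begin{proof}
Let $z$ be regular. Since $\Delta_1(z)\ne0$, we have $\partial_jF(z)\ne0$ for some
$j\in\{r+1,r+2,r+3\}$. Apply Lemma \ref{flow} to $\tau_{ij}$ for all $i>r$ with
$i\ne j$. It shows that near $z$
$$\phi=\psi_z(x_1,\dots,x_r)$$
for some function $\psi_z$.

Fix $k\le r$ and write $F=Ax_k^2+Bx_k+C$. Let $u$ denote the coordinates other
than $x_k,x_{r+1},x_{r+2},x_{r+3}$. Let $b\in(\BP^1)^{N-1}$ be obtained from $z$ by
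forgetting $x_k$. The functions $A,B,C$ vanish at $b$. Since $\Delta_k(z)\ne0$,
the functions $(A,B,C,u)$ are local coordinates at $b$.

Let $z'$ be a regular point which differs from $z$ at most in the $k$-th
coordinate. Take $s$ near $z_k$, $s'$ near $z'_k$, a small $A\ne0$, and $u$ near
$u(b)$. Put
$$B=-A(s+s'),\qquad C=Ass'.$$
This defines a point near $b$. The two points of $V$ above it have $x_k=s$ and
$x_k=s'$. They lie near $z$ and $z'$ respectively, and $\iota_k$ exchanges them.
Since $(x_k,A,B,u)$ are local coordinates on $V$ at $z$ and at $z'$, each of the
two points depends on $(s,s',A,u)$ by an analytic open embedding. Hence for
almost all values of the parameters
\begin{equation}\label{swap}
\psi_{z'}(x_1,\dots,s',\dots,x_r)=\rho_k\,\psi_z(x_1,\dots,s,\dots,x_r).
\end{equation}

Here $s$ and $s'$ vary independently. Taking $z'=z$, we see that $\psi_z$ does not
depend on $x_k$ near $z$. This holds for every $k\le r$. So $\phi$ equals a
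constant $v(z)$ on a neighbourhood $W_z$ of $z$, and this neighbourhood does not
depend on $\phi$. Now \eqref{swap} gives first $\rho_kv(z)=v(z)$, and then
$v(z')=v(z)$.

For almost every pair of points of $P(\Q_p)$, all points obtained by mixing their
coordinates are regular. Thus $v(z)$ has the same value $v$ for almost all $z$.
It has this value for every regular $z$, because $W_z$ contains a subset of
$P(\Q_p)$ of positive measure. Finally, let $j>r$. Evaluating
$\phi\circ\iota_j=\rho_j\phi$ near the fixed point given by Lemma \ref{reg}, we
get $\rho_jv=v$.
\end{proof}

Take $M=1$ and fix one of the sets $W=W_z$. We define $\Omega_p$ to be the largest
open subset of $V(\Q_p)$ that is contained in $\Gamma W$ up to a null set. It is
$\Gamma$-stable, since the elements of $\Gamma$ are local isomorphisms wherever
they are defined.

\begin{proposition}\label{mixing}
The set $\Omega_p$ contains every regular point of $P(\Q_p)$, and the action of
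$\Gamma$ on $\Omega_p$ is weakly mixing.
\end{proposition}

\begin{proof}
The first assertion is Proposition \ref{flop} applied to the characteristic
function of $\Gamma W$. By the same proposition, every invariant function is
constant on $W$, and hence on $\Omega_p$. So $\Omega_p$ is ergodic.

Consider a finite-dimensional invariant subspace of $L^2(\Omega_p)$. Let $\phi$ be
the vector formed by a basis of it, extended by zero to $V(\Q_p)$. On every smooth
fiber, $\tau_{ij}$ is a translation by an element of a profinite group. So the
unitary representation $n\mapsto\tau_{ij}^n$ on $L^2(V(\Q_p))$ extends to a
strongly continuous representation of $\widehat\Z$. Its restriction to a
finite-dimensional invariant subspace has finite image. Hence $\phi$ satisfies the
hypotheses of Proposition \ref{flop} for some $M$. Let $v$ be the resulting
vector. As $v$ is fixed by all the $\rho_k$, the set $\{\phi=v\}\cap\Omega_p$ is
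invariant, and it has positive measure. By ergodicity, $\phi=v$ on $\Omega_p$.
\end{proof}

It remains to estimate the measure of $\Omega_p$. Let $\bar f\in\sF_2(\F_p)$ define
a smooth curve on which $\tau_{12}$ has order $e$ prime to $p$. Over the smooth
forms, $\tau_{12}^e$ is a section of the Jacobian of the universal curve. Pull back
by this section a local equation of the zero section. We get a regular function
$\theta$ near $\bar f$, which vanishes at $\bar f$.

For a lift $f\in\sF_2(\Z_p)$ of $\bar f$, the kernel of reduction of the Jacobian is
isomorphic to $\Z_p$. It is topologically generated by $\tau_{12}^e$ if and only if
$\theta(f)\not\equiv0\pmod{p^2}$. Moreover
$$\theta(f+pg)\equiv\theta(f)+p\,d\theta_{\bar f}(\bar g)\pmod{p^2},$$
and $d\theta_{\bar f}(\bar f)=0$, since scaling a form does not change its curve.

\begin{lemma}\label{twist}
Suppose that the line $x_1=0$ meets $\{\bar f=0\}$ in two distinct $\F_p$-points.
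Then $d\theta_{\bar f}(\bar g)\ne0$ for some $\bar g$ divisible by $x_1$.
\end{lemma}

\begin{proof}
Take a lift $f$, with curve $E$ and line bundles $L_1,L_2$. Let $\eta$ be a
topological generator of the kernel of reduction. Embed $E$ again, using $x_1$ and
a basis of sections of $L_2+\eta$ that reduces to the old basis. After a change of
basis congruent to the identity, the two points with $x_1=0$ keep their second
coordinates. The new image then has an equation $f+pg$ with $x_1\mid g$. The
translation $\tau_{12}^e$ has changed by $\pm e\eta$, so $\theta$ has changed
modulo $p^2$.
\end{proof}

\begin{proposition}\label{measure}
We have $\mu_p(\Omega_p)\ge1-O(p^{-2})$.
\end{proposition}

\begin{proof}
All residue discs have the same measure. An edge of the graph of $F$ modulo $p$
gives a measure-preserving bijection between two residue discs, and this bijection
respects $\Omega_p$. By Theorem \ref{giant}, it is enough to find $\bar z\in\sG$
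such that $\Omega_p$ has relative measure at least $1-2p^{-2}$ in the residue disc
of $\bar z$.

\emph{Choice of $\bar z$.} Put $L:=\{r+1,\dots,N-1\}$. For $\bar z\in P(\F_p)$ and
$j\in L$, let $\Pi_j$ be the plane through $\bar z$ in directions $j,N$, and put
$\bar f_j:=F|_{\Pi_j}$. We require that:
\begin{itemize}
\item[(a)] $\bar z$ has finite coordinates and $\partial_NF(\bar z)\ne0$;
\item[(b)] each $\bar f_j$ defines a smooth curve on which the order of
$\tau_{jN}$ is prime to $p$;
\item[(c)] $d\theta_{\bar f_j}(\partial_iF|_{\Pi_j})\ne0$ for all distinct
$i,j\in L$;
\item[(d)] the map $P\dashrightarrow\BP^{25}$, given by restricting $F$ to the
directions $r+1,r+2,N$, is defined and smooth at $\bar z$.
\end{itemize}
Consider a random form in $x_i,x_j,x_N$ vanishing at the origin. It satisfies (b)
with probability $1-o(1)$, by Lemma \ref{order}. Its coefficient of $x_i$ is a
random element of $\sF_2$, independent of $\bar f_j$. So it satisfies (c) with
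probability $1-o(1)$, by Lemma \ref{twist}. By (G4) and Lemma \ref{equi}(2),
conditions (a)--(d) therefore fail at only $o(p^r)$ points of $P(\F_p)$. By Theorem
\ref{giant}, they hold at some $\bar z\in\sG$.

\emph{Coordinates on the disc.} Lift $\bar z$ to $z\in P(\Z_p)$. Identify the
residue disc with $\Z_p^d$ by $x_i=z_i+pt_i$ for $i<N$. Write $t=(u,w)$, where
$u=(t_1,\dots,t_r)$ and $w=(t_j)_{j\in L}$. Then $P$ is given by $w=0$.

For $j\in L$, restrict $F$ to the plane in directions $j,N$ through the point $t$,
and let $\lambda_j(t)\in\F_p$ be the reduction of the value of $\theta/p$ at this
form. This is an affine function of $t$ modulo $p$, and it does not involve $t_j$.
By (c), it involves $t_i$ for every other $i\in L$. If $\lambda_j(t)\ne0$, then the
orbit of $t$ under $\tau_{jN}$ is dense in the whole $j$-segment of the disc. So
the characteristic function $\phi$ of $\Omega_p$ is independent of $t_j$ on
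$\{\lambda_j\ne0\}$.

The linear parts of $\lambda_{r+1}(u,0)$ and $\lambda_{r+2}(u,0)$ are linearly
independent. Indeed, by (d), varying $u$ realizes every first-order variation of
the form in $x_{r+1},x_{r+2},x_N$ that vanishes at the origin, up to scaling. Lemma
\ref{twist} gives a variation divisible by $x_{r+1}$ that changes $\lambda_{r+1}$.
It vanishes on $\Pi_{r+2}$, so it does not change $\lambda_{r+2}$. The same holds
with the two indices exchanged. Put $Z:=\{\lambda_{r+1}=\lambda_{r+2}=0\}$. Then
each of the conditions $(u,w)\in Z$ and $(u,0)\in Z$ defines a set of relative
measure $p^{-2}$.

\emph{Fixing $u$.} We claim that, for almost every $u$, the function
$\phi(u,\cdot)$ equals a constant $\psi(u)$ outside $Z$. Put $n:=|L|$. Call a
residue class of $w$ modulo $p$ \emph{free} if no $\lambda_j$ vanishes on it. By
Fubini's theorem, $\phi(u,\cdot)$ is constant on each free class, and it has the
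same value on two free classes that differ in one coordinate. Starting from a free
class and changing each coordinate in turn, we reach at least $(p-n)^n>p^n/2$ free
classes. Hence the value is the same on all free classes. If a class has
$\lambda_j\ne0$ for some $j$, then by (c) it becomes free after a change of $t_j$.
This proves the claim.

Almost every point $(u,0)\notin Z$ is regular, so it has a neighbourhood in
$\Omega_p\setminus Z$ by Proposition \ref{mixing}. Therefore $\psi(u)=1$ for almost
all such $u$. Thus $\phi=1$ outside a set of relative measure at most $2p^{-2}$.
\end{proof}

\section{Proof of Theorem \ref{main1}}\label{sect6}

Let $F\in\sF_N(\Q)$ be general. The map \eqref{dom} remains dominant on
$\sU_\Q\times\A^{N-r}$. So the smooth geometrically irreducible variety $B_F$ has a
dense open set of points $b$ such that translation by $b$ carries $F$ into $\sU$.
By the Lang--Weil estimate and Hensel's lemma, for all $p$ outside a finite set
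$S$, translation by some $b\in\Z_p^{N-r}$ carries $F$ into $\sU(\Z_p)$. We enlarge
$S$ so that it contains $\infty$ and so that Section \ref{sect5} applies to all
$p\notin S$. This defines the sets $\Omega_p$.

Assertion (1) is Proposition \ref{measure}. Each $\Omega_p$ is weakly mixing by
Proposition \ref{mixing}. By Lemma \ref{wm} and induction, every finite product of
the $\Omega_p$ is ergodic. An invariant function in $L^2(\Omega)$ therefore has
constant conditional expectation on every finite product, so it is constant. This
proves (2).

Let $V^\circ$ be the set of points $x$ with finite coordinates and
$\partial_NF(x)\ne0$ such that, for all $i<N$, the curve $E_{iN}(x)$ is smooth and
$\tau_{iN}$ does not have order at most $12$ on it. This is a Zariski open set, and
it is non-empty by (G2). By Mazur's theorem \cite{Ma77}, a rational torsion point
of an elliptic curve over $\Q$ has order at most $12$. So Lemma \ref{open} applies
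to every $x\in V^\circ(\Q)$. In particular, $R_T$ is a neighbourhood of $x$.

Let $\Sigma'\subset\Sigma$ be finite, put $\Omega':=\prod_{p\in\Sigma'}\Omega_p$, and
let $R$ be the closure of $\Gamma x$ in $V_T\times V_{\Sigma'}$. Each $g\in\Gamma$
maps $R$ into itself wherever it is defined. Apply Lemma \ref{wm} once for each
$p\in\Sigma'$. It shows that the characteristic function of $R$ on
$V_T\times\Omega'$ depends, almost everywhere, only on the first variable. By Lemma
\ref{open}, this function equals $1$ on a product $B\times B'$ of open
neighbourhoods of $x$, and we may take $B'\subset\Omega'$. Since $R$ is closed, it
contains $B\times\Omega'$, and hence $\{x\}\times\overline{\Omega'}$.

If $g\in\Gamma$ is defined at $x$, it follows that $R$ contains
$\{g(x)\}\times\overline{\Omega'}$. Therefore
$R\supset R_T\times\overline{\Omega'}$. The opposite inclusion holds because the
sets $\Omega_p$ are stable. As $\Sigma'$ is arbitrary, this proves (3). \qed

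\section{Proof of Theorem \ref{main2}}\label{sect7}

The image of $\sU(\Q)\times\Q^{N-r}$ under \eqref{dom} is Zariski dense. So it
suffices to treat $F\in\sU(\Q)$. Then $F\in\sU(\Z_p)$ for all $p$ outside a finite
set $S$, and we can take $b=0$ at all these primes in Section \ref{sect6}.

Let $\pi:V\to(\BP^1)^r$ be the projection to the first $r$ coordinates. It has $P$
as a section. Its general fiber is a smooth ample hypersurface in $(\BP^1)^{N-r}$,
so it is geometrically irreducible, and it meets $V^\circ$. By Mazur's theorem and
the proof of Lemma \ref{reg}, all rational points of $P$ outside a proper closed
subset are regular. Hence we can choose a regular point $z\in P(\Q)$ such that the
fiber $Y$ of $\pi$ through $z$ is smooth and geometrically irreducible and meets
$V^\circ$. Regularity does not depend on the prime. So Proposition \ref{mixing}
gives
$$z\in\Omega_p\qquad\text{for all }p\notin S.$$

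The fiber $Y$ is itself a hypersurface of multidegree $(2,\dots,2)$, and Lemma
\ref{open} applies to $(Y,z)$. Its proof only uses translations along smooth curves
$E_{ij}$ with $i,j>r$, and along such curves the maps $\tau_{ij}$ of $V$ are
defined. Thus $\Gamma z$ is dense in a $p$-adic neighbourhood of $z$ in $Y$, and so
it is Zariski dense in $Y$. Choose
$$x\in\Gamma z\cap V^\circ(\Q).$$
Since $\Omega_p$ is stable, $x\in\Omega_p$ for all $p\notin S$. Theorem
\ref{main1}(3) with $T=S$ now gives
$$\overline{\Gamma x}=R_S\times\prod_{p\notin S}\overline{\Omega}_p,$$
where $R_S$ is a neighbourhood of $x$. We take $U$ to be its interior. The
remaining assertions follow from Theorem \ref{main1}(1). \qed

\end{document}
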